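\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gh}{\mathrm{gh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tint}{{\textstyle\int}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On free field realization and duality\\ of freely generated vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
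\maketitle

\begin{abstract}
We show that every vertex algebra $V$, freely generated by finitely many fields of weight at least $1$, has a canonical realization by power series in $\beta\gamma$-fields, and that its commutant $V^!$ is again freely generated. The algebra $V^!$ is the unique partner of $V$ that admits a BRST charge, and modules with Verma flags over $V$ and over $V^!$ form anti-equivalent categories. This extends the duality $c\leftrightarrow 26-c$ to non-linear Lie conformal superalgebras.
\end{abstract}

\section{Introduction}

Many chiral algebras of conformal field theory are quotients of freely generated vertex algebras, that is, of enveloping vertex algebras of non-linear Lie conformal superalgebras \cite{DSK1}. The freely generated vertex algebras include the universal affine and Virasoro vertex algebras and the quantum affine $W$-algebras $W^k(\fg,x,f)$ \cite{KRW}, \cite{KW1}. The latter have a free field realization, whose conformal vector was computed by Kac and Wakimoto in \cite{KW2}. That realization is produced by quantum reduction, so it is not available for an algebra $V$ given only by the $\lambda$-brackets of its generators. We construct a free field realization of another kind, which exists for every such $V$, and deduce from it a duality.

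Recall the duality in the case of linear $\lambda$-brackets. Two Virasoro algebras are complementary if their central charges add up to $26$, and two affine algebras are complementary if their levels add up to $-2h^\vee$. Complementary algebras are related in three ways. They act by commuting fields in the regular representation \cite{AG}, \cite{GMS}, \cite{FS}. Their tensor product carries a BRST charge, which defines semi-infinite cohomology \cite{F}, \cite{FGZ}. Finally, their categories of modules with Verma flags are anti-equivalent \cite{FF}, \cite{A}, \cite{S}.

These constructions use the Lie algebra spanned by the modes of the generators, which does not exist when the $\lambda$-brackets are non-linear. BRST charges were found by direct computation for $W_3$ \cite{TM}, \cite{BLNW}, for a class of quadratic algebras \cite{SSN}, for $W_4$ \cite{H}, and in some other cases of small rank; see \cite{BMP}. For principal $W$-algebras of simple Lie algebras, Dhillon \cite{D} constructed a semi-infinite pairing and proved the duality of Verma modules, using Whittaker models of loop group actions on categories. A general freely generated vertex algebra has no loop group and no level. As far as we know, no candidate for its complementary algebra has been proposed.

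The main results of the paper are Theorems \ref{th:1}, \ref{th:2} and \ref{th:3}. They hold for any vertex superalgebra $V$ freely generated by finitely many fields of weights $\Delta_i\geq 1$. Theorem \ref{th:1} embeds $V$ in a completed $\beta\gamma$-system, with one pair of fields for each generator, and shows that the commutant $V^!$ is freely generated by fields of the same weights. Theorem \ref{th:2} states that $V\otimes V^!$ carries a BRST charge, and that this property determines both $V^!$ and the charge. Theorem \ref{th:3} identifies the BRST cohomology with Ext groups, and gives the anti-equivalence between modules with Verma flags over $V$ and over $V^!$. It also follows that, if $V$ has no fields of weight $1$ and only the Virasoro field in weight $2$, then the central charge is the only obstruction to a BRST charge for $V$ alone (Corollary \ref{cor:1}). In Section \ref{sec:7} we compute $V^!$ for the $W$-algebras attached to basic Lie superalgebras. All the series are obtained recursively; we do not have closed formulas for them.

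The realization is a chiral quantization of the local symplectic realization of a Poisson manifold \cite{W}. The obstructions to it lie in the variational complex \cite{DSK2}, and they vanish by the Poincar\'e lemma. Deformations of vertex algebras are treated by related cohomological methods in \cite{BN}. The argument of Section \ref{sec:7} is modelled on Losev's decomposition theorem for finite $W$-algebras \cite{L} and on the factoring out of free fields in \cite{GS}.

All vector spaces are over $\CC$.

\section{Freely generated vertex algebras, free fields and BRST charges}

A vertex algebra will mean a vertex superalgebra with a $\frac12\ZZ$-grading by conformal weight. Homomorphisms preserve all gradings, commutators are supercommutators, and tensor product signs are often omitted. For $x$ of weight $\Delta$ we write $Y(x,z)=\sum x_{(n)}z^{-n-1}=\sum x_mz^{-m-\Delta}$.

Throughout, $V$ is freely generated by elements $a_1,\dots,a_r$ of parities $p(i)$ and weights $\Delta_i\geq1$. This means that the ordered monomials in the $\partial^na_i$, with no repeated odd factors, form a basis of $V$.

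Let $E$ be the free field algebra with generators $\beta_i,\gamma^i$ of parity $p(i)$, and let $F$ be the one with generators $b_i,c^i$ of the opposite parity. The non-zero $\lambda$-brackets are determined by
\begin{equation}
[{\beta_i}_\lambda\gamma^j]=\delta_{ij},\qquad [{b_i}_\lambda c^j]=\delta_{ij}.
\end{equation}
The elements $\beta_i,b_i$ have weight $\Delta_i$, and $\gamma^i,c^i$ have weight $1-\Delta_i$. The {\it ghost number} is $1$ for $c^i$, $-1$ for $b_i$, and $0$ for all other generators. The standard conformal vectors $L^E$ and $L^F$ have central charges $c_\gh$ and $-c_\gh$, where
\begin{equation}
c_\gh=\sum_i(-1)^{p(i)}\,2(6\Delta_i^2-6\Delta_i+1).
\end{equation}

Let $X$ be a tensor product of algebras of the three kinds $V$, $E$, $F$. A monomial of weight $\Delta$ with $m$ factors and $s$ derivatives has {\it order} $m+2s$ and {\it degree} $2\Delta-m-2s$. So a generator of weight $\Delta$ has degree $2\Delta-1$, and $\partial$ does not change the degree. The algebras $E$ and $F$ are graded by the degree.

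Denote by $\widehat X$ the space of formal linear combinations of ordered monomials of bounded weight and ghost number. All $n$-th products extend to $\widehat X$ by continuity (see Section \ref{sec:4}). An {\it inner automorphism} of $\widehat X$ is $\exp u_{(0)}$, where $u$ is even, of weight $1$ and ghost number $0$, and contains only monomials of order $\geq3$.

Let $V'$ be freely generated by elements $a_i'$ of the same parities and weights as the $a_i$, and let $C=V\otimes V'\otimes F$. A {\it BRST charge} for $(V,V')$ is an odd element $Q\in\widehat C$ of weight $1$ and ghost number $1$ such that
\begin{equation}\label{eq:Q}
Q=\sum_ic^i(a_i+a_i')+(\text{terms of order}\geq3),\qquad Q_{(0)}Q\in\partial\widehat C .
\end{equation}
Then $Q_{(0)}^2=0$. If all $a_i$ are even, the weight spaces of $C$ are finite-dimensional, so $\widehat C=C$ and $Q$ is a finite sum.

A {\it positive energy} $V$-module is a module $M=\bigoplus_{n\in\frac12\ZZ}M_n$ with $x_mM_n\subset M_{n-m}$ and $M_n=0$ for $n\ll0$. We call $n$ the energy, and morphisms preserve it. Let $\cO_d(V)$ be the category of such modules with $M_n=0$ for $n<-d$. For a finite-dimensional module $U$ over the Zhu algebra of $V$, the {\it Verma module} $M(U)[s]$ is the induced module with lowest component $U$ in energy $s$. Let $\cA(V)$ be the category of positive energy modules which have a finite filtration with Verma modules as quotients.

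We shall need two Fock modules. The $E$-module $S$ is generated by a vector killed by the $\beta_{i,m}$, $m>0$, and the $\gamma^i_m$, $m\geq0$. The $F$-module $S^\gh$ is generated by a vector killed by the $b_{i,m}$, $m\geq0$, and the $c^i_m$, $m>0$. We grade both by energy and degree, and $S^\gh$ also by ghost number, so that the generating vectors have all gradings zero.

In $S$ the degree is bounded below at each energy, and $S^\gh$ is finite-dimensional at each energy and ghost number. The free field part of a monomial of fixed weight and large order has a large negative degree, so any fixed mode of such a monomial kills any fixed vector. Hence $\widehat E$ acts on $S$, and $\widehat C$ acts on $M\otimes N\otimes S^\gh$ for all positive energy modules $M$ over $V$ and $N$ over $V'$. Given a BRST charge $Q$, we let
\begin{equation}
C^\bullet(M,N)=(M\otimes N\otimes S^\gh)_0
\end{equation}
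be the component of energy $0$, graded by ghost number, with the differential $Q_{(0)}$. Its cohomology is denoted by $H^j(M,N)$. The other components are obtained by shifting the energy of $M$.

\section{The dual vertex algebra $V^!$}

\begin{theorem}\label{th:1}
(a) There is a homomorphism $\pi:V\to\widehat E$ with
\[
\pi(a_i)=\beta_i+(\text{terms of order}\geq2).
\]
It is injective, and it is unique up to an inner automorphism of $\widehat E$.

(b) The commutant $V^!$ of $\pi(V)$ in $\widehat E$ is a vertex algebra, freely generated by elements $a_i^!=-\beta_i+(\text{terms of order}\geq2)$ of parities $p(i)$ and weights $\Delta_i$. The commutant of $V^!$ is $\pi(V)$. Thus $S$ is a $V\otimes V^!$-module.

(c) If $V$ has a conformal vector $L$ of central charge $c(V)$, then $V^!$ has a conformal vector $L^!$ of central charge $c_\gh-c(V)$.
\end{theorem}

\begin{theorem}\label{th:2}
(a) There is a BRST charge $Q$ for $(V,V^!)$. If $V$ is conformal, then $L+L^!+L^F\in Q_{(0)}\widehat C+\partial^2\widehat C$.

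(b) Let $Q'$ be a BRST charge for a pair $(V,V')$. Then there is an isomorphism $V^!\simeq V'$, under which $Q'$ is conjugate to $Q$ by an inner automorphism of $\widehat C$, modulo $\partial\widehat C$. In particular, $(V^!)^!\simeq V$.
\end{theorem}

\begin{theorem}\label{th:3}
There is an exact anti-equivalence $D:\cA(V)\to\cA(V^!)$, with exact inverse, such that
\[
D(M(U)[s])\simeq M(U^\sharp)[-s],\qquad \dim U^\sharp=\dim U .
\]
For $M\in\cA(V)$ and any positive energy $V^!$-module $N$ there are natural isomorphisms
\begin{equation}\label{eq:ext}
H^j(M,N)\simeq\Ext^j(DM,N),\qquad j\in\ZZ,
\end{equation}
where Ext is computed in $\cO_d(V^!)$ for any sufficiently large $d$. For $M_1,M_2\in\cA(V)$ one has $\Ext^j(M_1,M_2)\simeq\Ext^j(DM_2,DM_1)$.
\end{theorem}

A {\it critical BRST charge} for $V$ is an element of $(V\otimes F)^\wedge$ which satisfies the above definition with the $a_i'$ omitted.

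\begin{corollary}\label{cor:1}
(a) A critical BRST charge for $V$ exists if and only if there is a homomorphism $V^!\to\CC$.

(b) Suppose that $V$ is conformal, $V_1=0$ and $V_2=\CC L$. Then a critical BRST charge exists if and only if $c(V)=c_\gh$.
\end{corollary}

\section{Proof of Theorem \ref{th:1}}\label{sec:4}

A {\it formal vertex algebra} is a topologically free $\CC[[\ep]]$-module $A$ with compatible vertex algebra structures on the $A/\ep^nA$. These are graded by weight, ghost number and degree, and the last two gradings are preserved by all products. The element $\ep$ has weight $0$, ghost number $0$ and degree $1$. All elements and maps that we consider are homogeneous, and tensor products are completed. We put $\bar A=A/\ep A$, and $\equiv$ means congruence modulo $\ep$.

The space $\tint A=\varprojlim A/(\ep^nA+\partial A)$ is a Lie superalgebra with bracket $[\tint x,\tint y]=\tint x_{(0)}y$, and it acts on $A$ by the derivations $x_{(0)}$. Inner automorphisms of $A$ are the $\exp u_{(0)}$, where $u\in\ep A$ is even, of weight $1$, ghost number $0$ and degree $0$. By the Campbell--Hausdorff formula they form a complete group, which is normal in the group of all automorphisms.

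For $X$ as in Section 2 and a generator $x$ of weight $\Delta$, put $\tilde x=\ep^{2\Delta-1}x\in X[\ep,\ep^{-1}]$. Let $R(X)$ be the $\CC[\ep]$-span of the ordered monomials in the $\partial^n\tilde x$, and let $X_\ep$ be its $\ep$-adic completion. We have $E_\ep=E[[\ep]]$ and $F_\ep=F[[\ep]]$.

\begin{lemma}\label{lem:rees}
(a) $V_\ep$ is a formal vertex algebra, and its reduction is the commutative vertex algebra of differential polynomials in the $\tilde a_i$. Conversely, a formal vertex algebra with this graded reduction is $V'_\ep$ for a freely generated $V'$.

(b) Let $A$ be a formal vertex algebra and let $x_i\in A/\ep^nA$. Let $\psi$ be the $\CC[\ep]$-linear map which replaces $\tilde a_i$ by $x_i$ in ordered monomials. If $\psi[{\tilde a_i}{}_\lambda\tilde a_j]=[{x_i}_\lambda x_j]$ for all $i,j$, then $\psi$ is a homomorphism.
\end{lemma}

\begin{proof}
A monomial of order $o$ in $a_{i(n)}a_j$ enters $\tilde a_{i(n)}\tilde a_j$ with the factor $\ep^{2n+o}$. Here $2n+o>0$ for $n\geq0$, since $\Delta_i+\Delta_j>1$. Therefore the $\CC[\ep]$-subalgebra $R\subset V[\ep]$ generated by the $\tilde a_i$ is commutative modulo $\ep R$. So $R/\ep R$ is spanned by ordered monomials, and $R=R(V)$ by induction on the degree. Conversely, there are finitely many monomials of each weight. Hence the homogeneous elements of the given formal algebra span a vertex algebra over $\CC[\ep]$, with a basis of ordered monomials, and we obtain $V'$ by putting $\ep=1$.

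For (b), apply the same argument to the subalgebra of $V_\ep/\ep^n\times A/\ep^n$ generated by the pairs $(\tilde a_i,x_i)$. It is spanned by the ordered monomials in these pairs, so it is the graph of $\psi$.
\end{proof}

Putting $\ep=1$ identifies the elements of $X_\ep$ of weight $\Delta$ and degree $e$ with the elements of $\widehat X$ of weight $\Delta$ whose monomials have order $\geq2\Delta-e$. This defines the products on $\widehat X$ and matches the two notions of inner automorphism. From now on we work in $X_\ep$ and omit the tildes. Thus Theorem \ref{th:1}(a) concerns homomorphisms $V_\ep\to E_\ep$ with $a_i\mapsto\beta_i$ modulo $\ep$. A BRST charge is an element $Q\in C_\ep$ of degree $0$ with $Q\equiv\sum c^i(a_i+a'_i)$ and $[\tint Q,\tint Q]=0$.

Let $\Gamma=\bigoplus_m\Gamma^m$ be the commutative vertex algebra of differential polynomials in auxiliary variables $\xi^i$ of parity $p(i)+1$, weight $1-\Delta_i$ and degree $1-2\Delta_i$. Here $m$ is the number of factors. Let $A$ be a formal vertex algebra and let $I$ be an ideal with $A/I$ topologically free. Let $\bar x_i\in\bar A$ have the same gradings as the $a_i$, and suppose that $[{\bar x_i}{}_\lambda\bar x_j]=0$. Then $\delta=(\sum\xi^i\bar x_i)_{(0)}$ is a differential on $\Gamma\otimes\bar A$, and
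\[
\delta u=\sum_{i,n}\frac{\partial^n\xi^i}{n!}\,\bar x_{i(n)}u,\qquad u\in\bar A .
\]
We call a homomorphism from $V_\ep$ to $A$ or to $A/I$ {\it normalized} if it sends $a_i$ to $\bar x_i$ modulo $\ep$.

\begin{lemma}\label{lem:lift}
Suppose that $(\Gamma\otimes\bar I,\delta)$ is exact at $\Gamma^m\otimes\bar I$ for all $m>0$.

(a) Any normalized homomorphism $V_\ep\to A/I$ lifts to a normalized homomorphism $\psi:V_\ep\to A$.

(b) Any two such lifts are conjugate by an inner automorphism $\exp u_{(0)}$ with $u\in\ep I$.

(c) The commutant $K$ of $\psi(V_\ep)$ in $I$ is topologically free, and its reduction is the kernel of $\delta$ on $\bar I$.

(d) If $u\in I$ and all $[u_\lambda\psi(a_i)]$ are divisible by $\lambda^l$, then $u\in K+\partial^lI$. Also, $K\cap\partial^lI=\partial^lK$.
\end{lemma}

\begin{proof}
For $m>0$ the operator $\partial$ is injective on $\Gamma^m\otimes Y$ for any $\CC[\partial]$-module $Y$, as one sees from the terms with the most derivatives in $\Gamma^m$. Hence $\tint(\Gamma^m\otimes A)$ has no $\ep$-torsion. Moreover, $\tint(\Gamma\otimes\bar I)$ is exact for $m>0$. Indeed, if $\delta\theta=\partial\eta$, then $\delta\eta=0$, so $\eta=\delta\eta'$, and $\theta-\partial\eta'$ is closed, hence exact.

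Recall that $\tint(\Gamma^1\otimes A)=\bigoplus\xi^iA$, and that $\tint(\Gamma^2\otimes A)$ is the space of arrays $\omega_{ij}(\lambda)$ which satisfy the skewsymmetry of a $\lambda$-bracket \cite{DSK2}. For $\Xi=\tint\sum\xi^ix_i$, the element $[\Xi,\Xi]$ corresponds to the array $[{x_i}_\lambda x_j]$. Let $\alpha=\tint\sum\xi^ia_i$. By Lemma \ref{lem:rees} we have $[\alpha,\alpha]=\ep\alpha_1$, and $[\alpha,\alpha_1]=0$ by the Jacobi identity.

(a) A lift modulo $\ep$ is given by the $\bar x_i$. Let $\psi_n$ be a lift modulo $\ep^n$. Choose $x_i\in A/\ep^{n+1}$ which lift both $\psi_n(a_i)$ and the prescribed images in $A/I$. Then
\[
[\Xi,\Xi]-\ep\psi_n(\alpha_1)=\ep^n\omega\pmod{\ep^{n+1}},\qquad\omega\in\tint(\Gamma^2\otimes\bar I).
\]
Take the bracket with $\Xi$. The left-hand side gives $-\ep\psi_n[\alpha,\alpha_1]=0$, so $\delta\omega=0$ and $\omega=\delta\theta$. Replacing $\Xi$ by $\Xi-\frac12\ep^n\theta$ makes the left-hand side zero. Now Lemma \ref{lem:rees}(b) gives a lift modulo $\ep^{n+1}$.

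(b) Let $\psi'(\alpha)=\psi(\alpha)+\ep^n\theta$ with $n\geq1$. Comparing the images of $[\alpha,\alpha]=\ep\alpha_1$ modulo $\ep^{n+1}$, we get $\delta\bar\theta=0$. So $\bar\theta=\delta\tint\bar u$ for some $u\in I$, and $\psi'$ agrees with $\exp(-\ep^nu_{(0)})\psi$ modulo $\ep^{n+1}$. Now iterate.

(c) Put $\Xi=\psi(\alpha)$. Let $u\in I$ and $\Xi_{(0)}u=\ep^n\theta$ with $n\geq1$. Then $u$ commutes with $\psi(V_\ep)$ modulo $\ep^n$. Therefore $2\Xi_{(0)}^2u=\ep\psi(\alpha_1)_{(0)}u$ is divisible by $\ep^{n+1}$. So $\delta\bar\theta=0$ and $\bar\theta=\delta\bar v$, and $u-\ep^nv$ commutes with $\psi(V_\ep)$ modulo $\ep^{n+1}$. Thus $K$ maps onto the kernel of $\delta$. Clearly $K$ is closed and $K\cap\ep I=\ep K$.

(d) By skewsymmetry, the hypothesis gives $\Xi_{(0)}u=\partial^l\theta$ with $\theta\in\Gamma^1\otimes I$. Then $\delta\bar\theta=0$, so $\bar\theta=\delta\bar v$ and $\delta(\bar u-\partial^l\bar v)=0$. By (c), $u=z+\partial^lv+\ep u'$ with $z\in K$. The element $u'$ satisfies the same hypothesis, and we iterate. The last claim follows from $[\partial v{}_\lambda y]=-\lambda[v_\lambda y]$.
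\end{proof}

\begin{remark}\label{rem:dR}
Let $I=A$ and $\bar A=E\otimes B$. Let $\bar x_i=\pm\beta_i+z_i$, with $z_i$ central in $B$. As a superspace, $E$ is the algebra of polynomials in the $\partial^n\beta_i$ and $\partial^n\gamma^i$, and $\delta$ is, up to sign, the de Rham differential in the variables $\partial^n\gamma^i$. By the Poincar\'e lemma, Lemma \ref{lem:lift} applies, and the kernel of $\delta$ on $\bar A$ is $\CC[\partial^n\beta_i]\otimes B$.
\end{remark}

We now prove the theorem. Apply Lemma \ref{lem:lift} to $A=I=E_\ep$ and $\bar x_i=\beta_i$. Parts (a) and (b) give the existence and uniqueness of $\pi$. It is injective because it is injective modulo $\ep$. By part (c) and Lemma \ref{lem:rees}(a), the commutant is $V^!_\ep$, where $V^!$ is freely generated. Applying (c) to $V^!_\ep$, we see that its commutant has the same reduction as the subalgebra $\pi(V_\ep)$, so they are equal. This proves Theorem \ref{th:1}(a) and (b).

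For (c) we invert $\ep$. The $0$-th and first products by $L^E$ and by $\pi(L)$ agree on $\pi(V_\ep)$. Hence Lemma \ref{lem:lift}(d), with $l=2$, gives
\begin{equation}\label{eq:L}
\pi(L)+L^!=L^E-\partial^2v,
\end{equation}
where $L^!$ lies in the commutant and $v$ has weight $0$. On $V^!$ the operator $L^!_{(0)}$ is $\partial$, and $L^!_{(1)}$ is the weight operator. Also $L^!_{(2)}L^!=0$ by skewsymmetry. So $L^!$ is a conformal vector.

Denote the element (\ref{eq:L}) by $T$, and compute modulo the image of $\partial$. If $T'$ is $T$ or $L^E$, then $T'_{(3)}\partial^2v=6T'_{(1)}v=0$. By skewsymmetry, it follows that
\[
T_{(3)}T=T_{(3)}L^E=L^E_{(3)}T=L^E_{(3)}L^E .
\]
Since the vacuum vector is not a derivative, $c(V)+c(V^!)=c_\gh$. This completes the proof of Theorem \ref{th:1}.

\section{Proof of Theorem \ref{th:2} and Corollary \ref{cor:1}}

Let $Q^0=\sum c^i\beta_i\in E\otimes F$ and $q=Q^0_{(0)}$. In the next two lemmas the $\Delta_i$ may be arbitrary half-integers. We regard $E\otimes F$ as a polynomial superalgebra, and write $E\otimes F=\CC\oplus(E\otimes F)_+$, where the second summand is spanned by the non-constant monomials. Let $Z$ and $J$ be the kernel and the image of $q$ in ghost number $0$.

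\begin{lemma}\label{lem:hom}
(a) There is an odd operator $H$ on $(E\otimes F)_+$ which commutes with $\partial$ and satisfies $[q,H]=1$. In particular, $Z=\CC\oplus J$, and $J$ is an ideal of $Z$.

(b) There is an odd operator $H'$ on $E\otimes F$, commuting with all $\beta_{i(n)}$, $n\geq0$, such that $qH'$ projects the component of ghost number $0$ onto $J$.
\end{lemma}

\begin{proof}
The operator $q$ is the derivation of the polynomial superalgebra which commutes with $\partial$ and sends $\gamma^i\mapsto c^i$, $b_i\mapsto\pm\beta_i$. Consider the two derivations which commute with $\partial$, are given by $c^i\mapsto\gamma^i$ and by $\beta_i\mapsto\pm b_i$ respectively, and kill the other generators. Their commutators with $q$ count the factors $\gamma,c$ and the factors $\beta,b$ respectively. For $H$ we take their sum, divided by the total number of factors. For $H'$ we take the second one, divided by the number of factors $\beta,b$, and we put $H'=0$ where this number is zero. This number is positive on $J$, so $qH'=1$ on $J$.
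\end{proof}

\begin{lemma}\label{lem:split}
Let $B$ be a formal vertex algebra. Let $Q\in B\otimes E\otimes F$ be odd, of weight $1$, ghost number $1$ and degree $0$. Suppose that $[\tint Q,\tint Q]=0$ and $Q\equiv Q^0+\bar R$ with $\bar R\in\bar B$. Then an inner automorphism takes $\tint Q$ to $\tint(Q^0+R)$, where $R\in B$ lifts $\bar R$ and $[\tint R,\tint R]=0$.
\end{lemma}

\begin{proof}
Suppose that $\tint Q=\tint(Q^0+R+\ep^n\theta)$ modulo $\ep^{n+1}$, with $n\geq1$, $R\in B$ and $\theta\in\bar B\otimes(E\otimes F)_+$. Put $q'=q+\bar R_{(0)}$. The component of the equation $[\tint Q,\tint Q]=0$ in $B\otimes(E\otimes F)_+$ gives $\tint q'\theta=0$. Since $[q',H]=1$, we have $\tint\theta=\tint q'H\theta$. So $\exp(\ep^n(H\theta)_{(0)})$ removes the term $\ep^n\theta$. Now iterate. The component of the same equation in $B$ gives the last claim.
\end{proof}

Let $V'$ be freely generated by elements $a_i'$ as in Section 2, and put $A=E\otimes V'_\ep\otimes F$. We make two observations.

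First, Lemma \ref{lem:lift} applies to homomorphisms from $V'_\ep$ with the data
\begin{equation}\label{eq:data}
V'_\ep\otimes Z\ \supset\ I=V'_\ep\otimes J,\qquad\bar x_i=a_i'-\beta_i .
\end{equation}
Indeed, by Lemma \ref{lem:hom}(b) the complex $\Gamma\otimes\bar I$ is a direct summand of the complex $\Gamma\otimes\bar A$ of Remark \ref{rem:dR}. The quotient by $I$ is $V'_\ep$.

Second, let $w=-\sum\gamma^ia_i'$. The derivation $w_{(0)}$ kills $F$ and the $\gamma^i$, and it sends $\beta_i$ to $a_i'$. It is divisible by $\ep$ on the subalgebra generated by $V'_\ep$ and the $\gamma^i$. So it is locally nilpotent modulo each $\ep^n$, and $\sigma=\exp w_{(0)}$ is an automorphism of $A$ with
\[
\sigma(\beta_i)\equiv\beta_i+a_i',\qquad\sigma(a'_i)\equiv a'_i,\qquad\sigma|_F=1 .
\]
Changing the $a'_i$ by multiples of $\ep$ changes $w$ by a multiple of $\ep$. By the Campbell--Hausdorff formula this changes $\sigma$ by an inner automorphism.

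We denote by $\iota$ the inclusion of $V^!_\ep$ in the factor $E_\ep$ of $A$. By Lemma \ref{lem:lift}(c), the commutant of its image is $\pi(V_\ep)\otimes V'_\ep\otimes F$, which we identify with $C_\ep$.

\medskip
\noindent{\it Existence.} Take $V'=V^!$ and $a'_i=a^!_i$. By Lemma \ref{lem:lift}(a) for the data (\ref{eq:data}), the identity map of $V'_\ep$ lifts to a homomorphism
\[
\psi:V'_\ep\to V'_\ep\otimes Z,\qquad\psi(a_i')\equiv a'_i-\beta_i .
\]
Both $\sigma\psi$ and $\iota$ send $a'_i$ to $-\beta_i$ modulo $\ep$. By Lemma \ref{lem:lift}(b) and Remark \ref{rem:dR}, there is an inner automorphism $\tau$ of $A$ with $\tau\sigma\psi=\iota$. Put $g=\tau\sigma$.

Since $q$ kills the image of $\psi$, the derivation $g(Q^0)_{(0)}$ kills the image of $\iota$. By Lemma \ref{lem:lift}(d), $g(Q^0)=Q+\partial v$ with $Q\in C_\ep$. Here $\partial v\equiv0$, because a non-zero derivative has order $\geq3$. Hence $Q\equiv\sum c^i(\beta_i+a'_i)$, where $\beta_i\equiv\pi(a_i)$. Finally, $Q_{(0)}Q\in C_\ep\cap\partial A=\partial C_\ep$. So $Q$ is a BRST charge.

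\medskip
\noindent{\it The conformal vector.} Let $K$ be the commutant of $\psi(V'_\ep)$ in $A$, so that $gK=C_\ep$. We claim that $K\cap I\subset qK$. Indeed, if $z\in K\cap I$, then $\bar z=qH'\bar z$, and $H'\bar z$ lifts to some $y\in K$ by Lemma \ref{lem:lift}(c). Then $z-qy\in\ep(K\cap I)$, and we iterate.

Now invert $\ep$. Let $L'$ be the copy of $L^!$ in $V'$, and let $T=L^E+L'+L^F$. Since $L^E+L^F\in J$, we have $T-\psi(L')\in I$. By Lemma \ref{lem:lift}(d) and the claim,
\[
T-\psi(L')\in qK+\partial^2A .
\]
For $u$ of weight $1$, skewsymmetry gives $u_{(0)}T\in\partial^2A$. Hence $gT\in T+\partial^2A$. Applying $g$ and using (\ref{eq:L}), we obtain
\[
\pi(L)+L'+L^F\in Q_{(0)}C_\ep+\partial^2A .
\]
As $C_\ep\cap\partial^2A=\partial^2C_\ep$, part (a) is proved.

\medskip
\noindent{\it Uniqueness.} Let $Q'$ be a BRST charge for $(V,V')$, regarded as an element of $A$ via $\pi$. Let $\sigma'$ be the automorphism $\sigma$ attached to the generators of $V'$. Then $\sigma'^{-1}Q'\equiv Q^0$. The algebra $V'_\ep$ has no elements of ghost number $1$. So, by Lemma \ref{lem:split}, there is an inner automorphism $\tau'$ such that $h=\tau'\sigma'^{-1}$ takes $\tint Q'$ to $\tint Q^0$.

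The derivation $Q'_{(0)}$ kills the image of $\iota$. Therefore $\psi'=h\iota$ maps $V^!_\ep$ to $V'_\ep\otimes Z$, and $\psi'(a_i^!)\equiv a'_i-\beta_i$. Its composition with the projection to $V'_\ep$ is an isomorphism modulo $\ep$, hence an isomorphism. We use it to identify $V'$ with $V^!$.

Now $\psi$ and $\psi'$ are two normalized lifts of the identity map for the data (\ref{eq:data}). By Lemma \ref{lem:lift}(b), $\eta\psi'=\psi$ for some $\eta=\exp u_{(0)}$ with $u\in\ep I$. Since $qu=0$, the automorphism $\eta$ fixes $\tint Q^0$. Hence
\[
g\eta h=\tau\sigma\eta\tau'\sigma'^{-1}
\]
takes $\tint Q'$ to $\tint Q$ and fixes the image of $\iota$ pointwise. It is inner, because $\sigma\sigma'^{-1}$ is. Write it as $\exp u'_{(0)}$. Then $u'_{(0)}$ kills the image of $\iota$, so by Lemma \ref{lem:lift}(d) we can take $u'\in\ep C_\ep$. By the same lemma, $\tint C_\ep$ embeds in $\tint A$. This gives the required conjugation.

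The definition (\ref{eq:Q}) is symmetric in $V$ and $V'$, so $(V^!)^!\simeq V$. Theorem \ref{th:2} is proved.

\begin{remark}
If $\exp u_{(0)}$ is an inner automorphism of $\widehat C$, then $u_{(0)}$ lowers the degree in $S^\gh$. Hence it is nilpotent on each $C^j(M,N)$. So conjugate BRST charges define naturally isomorphic complexes.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:1}]
(a) A homomorphism $V^!\to\CC$ takes $Q$ to a critical BRST charge. Conversely, let $Q'$ be a critical BRST charge. Then $\pi(Q')\equiv Q^0$, and by Lemma \ref{lem:split} an inner automorphism of $E_\ep\otimes F$ takes $\tint\pi(Q')$ to $\tint Q^0$. It maps $V_\ep^!$ to $Z[[\ep]]$, and we compose with $Z\to Z/J=\CC$.

(b) We have $V^!_1=0$ and $V^!_2=\CC L^!$. A homomorphism to $\CC$ kills $L^!$, so its existence implies $c(V^!)=0$.

Conversely, let $c(V^!)=0$. The ideal generated by $L^!$ is spanned by the $x_{(n)}L^!$. By skewsymmetry, its component of weight $0$ is $\sum_mL^!_mV^!_m$. Since $L^!_1$ and $L^!_2$ generate all $L^!_m$ with $m>0$, this component equals $L^!_1V^!_1+L^!_2V^!_2=0$. The ideal contains the image of $L^!_0$, so the quotient by it is $\CC$. It remains to use Theorem \ref{th:1}(c).
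\end{proof}

\section{Proof of Theorem \ref{th:3}}

Fix $d$. For $n\geq-d$ the functor $N\mapsto N_n$ on $\cO_d(V)$ is represented by a projective module $P_n$, generated by a vector $v_n$ of energy $n$. It is a quotient of the enveloping algebra of $V$ defined in \cite{FZ}. We order monomials in the modes $a_{i,m}$ so that $m$ increases from left to right. The {\it height} of a monomial is the sum of its positive indices $m$.

\begin{lemma}\label{lem:pbw}
(a) The ordered monomials of height $\leq n+d$, applied to $v_n$, form a basis of $P_n$. The $R(V)$-submodule of $P_n[\ep]$ generated by $v_n$ is free over $\CC[\ep]$. Its reduction is the polynomial superalgebra in the $a_{i,m}$ modulo the monomials of height $>n+d$.

(b) The $R(V)$-submodule of $M(U)[\ep]$ generated by $U$ is free over $\CC[\ep]$. Its reduction is $\CC[a_{i,m}:m<0]\otimes U$, on which the $a_{i,m}$ with $m\geq0$ act by zero.
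\end{lemma}

\begin{proof}
(a) All modes commute on the reduction of the submodule, and monomials of height $>n+d$ kill $v_n$. By induction on the degree, the remaining ordered monomials span the submodule.

Suppose that a non-trivial linear combination $Y$ of these monomials kills $v_n$ in $P_n$. By Theorem \ref{th:1}, $S$ is a $V$-module. Shifting its energy, we see that $Y$ kills $S_l$ for all $l\leq n+d$. The operator $a_{i,m}$ acts on $S$ as $\beta_{i,m}$ plus operators of lower degree. So the part of $Y$ of highest degree is a non-zero polynomial in the $\beta_{i,m}$ which kills these $S_l$.

Choose a monomial of least height $l$ in this polynomial. For $m>0$ the operator $\beta_{i,m}$ is the derivative with respect to $\gamma^i_{-m}$. Apply the polynomial to the monomial in the $\gamma^i_{-m}$ which is dual to the positive part of the chosen one. This vector lies in $S_l$, and the result is a non-zero polynomial in the $\beta_{i,m}$, $m\leq0$. This is a contradiction.

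(b) For $n=d=0$, the energy $0$ component of $P_0$ is the Zhu algebra, and $M(U)$ is the tensor product of $P_0$ and $U$ over it. By (a), the ordered monomials in the negative modes form a basis of $P_0$ over the Zhu algebra. Finally, the zero modes of the generators of $R(V)$ map $U$ to $\ep U[\ep]$.
\end{proof}

From now on $P_n$ denotes the projective module in $\cO_d(V^!)$. For $M\in\cA(V)$ and $N\in\cO_d(V^!)$ we have
\[
C^\bullet(M,N)=\bigoplus_n(M\otimes S^\gh)_{-n}\otimes N_n .
\]
The sum is finite, and the first factors are finite-dimensional in each ghost number. The differential is natural in $N$. Hence
\begin{equation}\label{eq:K}
C^\bullet(M,N)=\Hom(K_\bullet(M),N),\qquad K_\bullet(M)=\bigoplus_n(M\otimes S^\gh)_{-n}^*\otimes P_n ,
\end{equation}
where $K_\bullet(M)$ is a complex of projective modules with $K_j(M)=0$ for $j\ll0$. The contravariant functor $K_\bullet$ is exact.

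\begin{lemma}\label{lem:verma}
Let $M=M(U)[s]$ and $d\geq s$. Then $H_j(K_\bullet(M))=0$ for $j\neq0$, and $H_0(K_\bullet(M))$ is a Verma module $M(U^\sharp)[-s]$. The subspace $U^*\otimes v_{-s}$ projects isomorphically onto $U^\sharp$ when $d=s$.
\end{lemma}

\begin{proof}
We may assume that $s=0$. Take the $\CC[\ep]$-forms of $M$ and $P_n$ given by Lemma \ref{lem:pbw}, and the form $S^\gh[\ep]$. They define a complex $K_\ep$ of $R(V^!)$-modules, which is free over $\CC[\ep]$ and equals $K_\bullet(M)$ at $\ep=1$. In each energy and homological degree, its grading by degree is bounded below. By (\ref{eq:Q}), the differential of $\bar K=K_\ep/\ep K_\ep$ is the transpose of
\begin{equation}\label{eq:three}
\sum_{i,\,m>0}c^i_ma_{i,-m}+\sum_{i,\,m\geq0}c^i_{-m}a^!_{i,m}+\sum_{i,\,m>0}c^i_ma^!_{i,-m}.
\end{equation}

For a basis vector of $\bar K$, let $l$ be the energy of its factor dual to $M\otimes S^\gh$, that is $-n$, plus the height of its factor in $P_n$. By Lemma \ref{lem:pbw}, the only restriction on these factors is $l\leq d$. The transposes of the first two sums in (\ref{eq:three}) preserve $l$, and the transpose of the third increases it.

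Filter $\bar K$ by $l$. The associated graded complex is the part $l\leq d$ of the tensor product of three complexes:
\begin{itemize}
\item the space $U^*\otimes\CC[a^!_{i,m}:m<0]$, with zero differential;
\item the dual of the Koszul complex of the variables $a_{i,-m}$, $m>0$;
\item the Koszul complex of the variables $a^!_{i,m}$, $m\geq0$.
\end{itemize}
So the subcomplex of modules $\{l>0\}$ is acyclic. The homology of $\bar K$ is therefore the module $U^*\otimes\CC[a^!_{i,m}:m<0]$, placed in homological degree $0$.

By the long exact sequence for multiplication by $\ep$ and the graded Nakayama lemma, $H_j(K_\ep)=0$ for $j\neq0$, and $H_0(K_\ep)$ is free over $\CC[\ep]$ with this reduction. Hence $H_0(K_\bullet(M))$ is generated by its lowest component $U^\sharp$, which has energy $0$ and dimension $\dim U$. So it is a quotient of $M(U^\sharp)$. By Lemma \ref{lem:pbw}(b) the two modules have the same graded dimension, so they are isomorphic. The last claim holds modulo $\ep$, hence at $\ep=1$.
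\end{proof}

By Lemma \ref{lem:verma} and induction on the length of a Verma flag, for $M\in\cA(V)$ and large $d$ the complex $K_\bullet(M)$ has homology only in degree $0$. Denote this homology by $DM$. Then $DM\in\cA(V^!)$, the functor $D$ is exact, and (\ref{eq:K}) gives (\ref{eq:ext}). The module $DM$ does not depend on $d$, since it represents the functor $H^0(M,\cdot)$.

Exchanging the roles of $V$ and $V^!$, we obtain an exact functor $D^!:\cA(V^!)\to\cA(V)$. For $M\in\cA(V)$ and $N\in\cA(V^!)$ we have
\begin{equation}\label{eq:adj}
\Ext^j(DM,N)\simeq H^j(M,N)\simeq\Ext^j(D^!N,M).
\end{equation}
For $j=0$ and $N=DM$, the identity map of $DM$ corresponds to a natural morphism $e_M:D^!DM\to M$.

Let $M=M(U)[0]$. Then $C^0(M,DM)=U\otimes U^\sharp$. By the last claim of Lemma \ref{lem:verma}, the identity map of $DM$ corresponds to a non-degenerate tensor $t\in U\otimes U^\sharp$. In the same way, the identity map of $D^!DM$ corresponds to a non-degenerate tensor $t'\in U^{\sharp\sharp}\otimes U^\sharp$. By naturality, $(e_M\otimes1)t'=t$. So $e_M$ is a morphism of Verma modules which is bijective on the lowest components, and hence it is an isomorphism.

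By shifting the energy and using the five lemma, $e_M$ is an isomorphism for all $M\in\cA(V)$. By symmetry, $DD^!$ is also isomorphic to the identity functor. The last claim of Theorem \ref{th:3} is (\ref{eq:adj}) with $M=M_2$ and $N=DM_1$. This completes the proof.

\section{Examples}\label{sec:7}

\noindent\textbf{7.1 Quantum affine $W$-algebras.} We use the notation of \cite{KW2}. Let $\fg$ be a basic Lie superalgebra with Killing form $2h^\vee(.|.)$, and let $(\fg,x,f,k)$ be a good datum. So $\fg=\bigoplus\fg_j$ is graded by $\ad x$, $f\in\fg_{-1}$ and $\fg^f\subset\fg_{\leq0}$. Elements of $\fg_j$ have weight $1-j$.

The algebra $W^k(\fg,x,f)$ is the homology of $V^k(\fg)\otimes F^{\rm ch}\otimes F^{\rm ne}$ with respect to $d_{(0)}$, where $[d_\lambda d]=0$ and
\[
d=\sum_i\varphi^i\big((-1)^{p(u_i)}u_i+(f|u_i)+\Phi_{u_i}\big)+(\text{terms cubic in }F^{\rm ch}).
\]
Here $\{u_i\}$ is a basis of $\fg_{>0}$, the $\varphi^i$ are charged fermions, which we give ghost number $1$, and the neutral fermion $\Phi_{u_i}$ is zero unless $u_i\in\fg_{1/2}$.

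By \cite{KW1}, Theorem 4.1, $W^k(\fg,x,f)$ is freely generated by cocycles $J^{\{a\}}$, where $a$ runs over a homogeneous basis of $\fg^f$. The element $J^{\{a\}}$ has the weight of $a$. It is the sum of $J^{(a)}$ and of a normally ordered differential polynomial in the neutral fermions and the $J^{(b)}$, $b\in\fg_{\leq0}$, of smaller weight. Here $J^{(b)}-b$ is quadratic in the charged fermions.

\begin{proposition}\label{prop:W}
For any good datum, $W^k(\fg,x,f)^!\simeq W^{-k-2h^\vee}(\fg,x,f)$.
\end{proposition}

\begin{lemma}\label{lem:darboux}
Let $\cF$ be freely generated by finitely many elements $y_i$ whose $\lambda$-brackets form a non-degenerate scalar matrix. If $A$ is a formal vertex algebra with $\bar A=\bar B\otimes\cF$, then this decomposition lifts to $A\simeq B\otimes\cF$, where $B$ is a formal vertex algebra.
\end{lemma}

\begin{proof}
Define $\Gamma$ and $\delta$ as in Section \ref{sec:4}, using the $y_i$ in place of the $\bar x_i$. After a linear change of the $\xi^i$, the operator $\delta$ is the de Rham differential in the $\partial^ny_i$. So the complex is exact for $m>0$. Repeat the proof of Lemma \ref{lem:lift}(a), replacing $\ep\psi_n(\alpha_1)$ by the central element of $\tint\Gamma^2$ given by the scalar matrix. We obtain lifts of the $y_i$ with the same $\lambda$-brackets.

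On $A/\ep^n$ the commuting operators $y_{i(m)}$, $m\geq0$, are locally nilpotent, and each vector is killed by almost all of them. Such a module over the Weyl--Clifford algebra is the tensor product of the Fock module $\cF$ and the joint kernel of these operators. This decomposition is natural, so it is compatible with $\ep$ and with change of $n$. Take for $B$ the limit of the joint kernels.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
For $a\in\fg_j$ put $\tilde a=\ep^{1-2j}(a+(f|a))\in V^k(\fg)[\ep,\ep^{-1}]$. Then
\[
[\tilde a{}_\lambda\tilde b]=-(f|[a,b])+\ep\widetilde{[a,b]}+\ep^2k\lambda(a|b).
\]
So the $\tilde a$ generate a formal vertex algebra $A^k_f$. The form $(f|[a,b])$ has radical $\fg^f$. Choose a graded complement $\fu\supset\fg_{>0}$ to $\fg^f$. By Lemma \ref{lem:darboux}, $A^k_f\simeq B\otimes\cF(\fu)$, where $\cF(\fu)$ is the free field algebra on $\fu$ and $\bar B$ is the algebra of differential polynomials on the generators $\fg^f$.

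We show that $B\simeq W^k(\fg,x,f)_\ep$. In $A^k_f\otimes F^{\rm ch}\otimes F^{\rm ne}$ we have $d\equiv\sum\varphi^i\beta_i$, where $\beta_i=(-1)^{p(u_i)}\tilde u_i+\Phi_{u_i}$. The $\beta_i$ are linearly independent, and they commute modulo $\ep$ since $[d_\lambda d]=0$. As $\dim\fg^f=\dim\fg_0+\dim\fg_{1/2}$, we have
\[
\dim\fu+\dim\fg_{1/2}=2\dim\fg_{>0}.
\]
So the $\beta_i$ span a Lagrangian subspace among the generators of $\cF(\fu)\otimes F^{\rm ne}$. Choosing a graded Lagrangian complement, we identify $\cF(\fu)\otimes F^{\rm ne}\otimes F^{\rm ch}$ with an algebra $E\otimes F$, in such a way that $d\equiv Q^0$.

By Lemma \ref{lem:split}, an inner automorphism takes $\tint d$ to $\tint Q^0$. It maps $W^k(\fg,x,f)_\ep$ to $B\otimes Z$, and we project to $B$. For $a\in\fg^f$ of weight $\Delta$ we have $\ep^{2\Delta-1}J^{\{a\}}\equiv\tilde a$. So the resulting homomorphism is an isomorphism modulo $\ep$, and
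\begin{equation}\label{eq:dec}
A^k_f\simeq W^k(\fg,x,f)_\ep\otimes\cF(\fu).
\end{equation}

Let $k'=-k-2h^\vee$. Let $F_\fg=F_{\fg^f}\otimes F_\fu$ be the ghost system attached to a homogeneous basis $\{e_i\}$ of $\fg^f\oplus\fu$. The algebra $V^k(\fg)\otimes V^{k'}(\fg)\otimes F_\fg$ contains the usual BRST element
\[
Q_\fg=\sum c^i(e_i+e'_i)+(\text{terms cubic in }F_\fg).
\]
It satisfies $[\tint Q_\fg,\tint Q_\fg]=0$, because $(k+k')(.|.)$ is minus the Killing form \cite{F}, \cite{FGZ}.

The shifts by $f$ and $-f$ cancel in $e_i+e'_i$. Hence $Q_\fg$ lies in $A^k_f\otimes A^{k'}_{-f}\otimes F_\fg$, and $Q_\fg\equiv\sum c^i(\tilde e_i+\tilde e'_i)$. Apply (\ref{eq:dec}) to both factors. The two copies of $\fu$ carry opposite forms, so the diagonal is Lagrangian. Thus the part of the sum with $e_i\in\fu$ is an element $Q^0$ as in Lemma \ref{lem:split}, and the part with $e_i\in\fg^f$ is $\bar R$.

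The element $R$ given by that lemma is a BRST charge for $W^k(\fg,x,f)$ and $W^{k'}(\fg,x,-f)$. By Theorem \ref{th:2}(b), the second algebra is the dual of the first. Finally, the automorphism $\exp(\pi\sqrt{-1}\ad x)$ of $\fg$ fixes $x$ and takes $f$ to $-f$.
\end{proof}

Consequently, by Theorem \ref{th:3}, the categories of modules with Verma flags over $W^k(\fg,x,f)$ and $W^{-k-2h^\vee}(\fg,x,f)$ are anti-equivalent for every basic Lie superalgebra, every good datum and every level. For principal $W$-algebras of simple Lie algebras, the duality of Verma modules and of their Ext groups is due to Dhillon \cite{D}.

\medskip
\noindent\textbf{7.2 Principal $W$-algebras.} Let $\fg$ be a simple Lie algebra, let $f$ be principal, and let $k\neq-h^\vee$. The weights $\Delta_i$ are the exponents of $\fg$ increased by $1$, so Corollary \ref{cor:1}(b) applies. Thus a critical BRST charge exists exactly when the central charge is $c_\gh$. For $\fg=sl_N$ this value is $2(N-1)(2N^2+2N+1)$. For $N=2,3,4$ it is $26$, $100$, $246$, in agreement with \cite{F}, \cite{TM}, \cite{H}.

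\medskip
\noindent\textbf{7.3 Isolated central charges.} By Theorem \ref{th:1}(c), the set of central charges of freely generated conformal vertex algebras, with generators of given weights and parities, is invariant under $c\mapsto c_\gh-c$. This applies also to algebras which belong to no continuous family.

For even generators of weights $(2,5)$ and $(2,8)$ we have $c_\gh=268$ and $c_\gh=700$. The irrational central charges found for these weights in \cite{BFK} are $134\pm60\sqrt5$ and $350\pm252\sqrt2$. The symmetry of such values about $c_\gh/2$ was noticed in \cite{X}, where it was asked what it means and whether the corresponding BRST charges exist. For the freely generated algebras, Theorems \ref{th:1} and \ref{th:2} answer both questions.

\end{document}
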